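# Countably categorical NIP groups are nilpotent-by-finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Krupiński's conjecture that every ω-categorical NIP group is nilpotent-by-finite. The same conclusion holds under NTP₂, and under $k$-dependence for any $k$. The algebraic part of the proof needs no tameness assumption: in every ω-categorical group, the abelian subnormal subgroups generate a nilpotent subgroup. This also proves Wilson's conjecture for all 4-Engel groups and for groups of exponent 4, 5 or 7.

## 1. Introduction

Krupiński conjectured in 2010 that every ω-categorical group without the independence property (NIP) is nilpotent-by-finite [Kr, Conjecture 0.2]. Dobrowolski and Wagner asked the same question for groups with a strong theory [DW, §8]. The obstacle has been Wilson's conjecture [Wi] that every locally nilpotent ω-categorical group is nilpotent.

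### Previous results

An ω-categorical group is known to be nilpotent-by-finite if it is:

- stable [Fe, BCM], or more generally without the strict order property [Ma];
- NIP with finitely satisfiable generics [Kr];
- generically stable [DK];
- of finite burden [DW].

The analogue for rings is known under NIP [Kr] and NTP₂ [DW]. For $n$-Engel Lie algebras of characteristic $p$, d'Elbée, Davoust and Tindzogho Ntsiri [dDT] proved that ω-categoricity and NIP imply nilpotency when $p>n$. D'Elbée and Traustason [dT] proved this for $p\ge n$ without NIP.

Without tameness assumptions, Wilson's conjecture is known for soluble groups [Wi], for 3-Engel groups and 4-Engel groups of odd exponent [dE2], and for $p$-groups whose 3-generator subgroups have class less than $p$ [dT].

### New results

**Theorem 1.** Let $G$ be an ω-categorical group. If its theory is NTP₂, or is $k$-dependent for some $k\ge1$, then $G$ is nilpotent-by-finite.

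NIP is 1-dependence, and strong theories are NTP₂. So Theorem 1 proves Krupiński's conjecture and answers the question of Dobrowolski and Wagner.

The Fitting subgroup $\operatorname{Fit}(G)$ is the subgroup generated by all nilpotent normal subgroups.

**Theorem 2.** If $G$ is any ω-categorical group, then $\operatorname{Fit}(G)$ is nilpotent and contains every abelian subnormal subgroup of $G$.

**Corollary 3.** A locally nilpotent ω-categorical group $G$ is nilpotent in each of the following cases.

- (a) Every nontrivial quotient of $G$ has a nontrivial abelian subnormal subgroup. This includes Fitting groups, Baer groups and hyperabelian groups.
- (b) For some $r\ge1$, every $r$-generator subgroup has derived length less than $r$. This holds if those subgroups have class less than $2^{r-1}$.
- (c) $G$ is 4-Engel.
- (d) $G$ has exponent 4, 5 or 7.

We do not prove Wilson's conjecture in full.

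### Method

The starting point is d'Elbée's treatment of 4-Engel Lie algebras in characteristic 3 [dE1]. He passes to a characteristically simple section generated by *toasties*, elements that generate abelian ideals. Every element is then a sum of boundedly many toasties, and identities can be linearized in any characteristic. He uses the identity
$$x^dy^d=(-1)^dy^dx^d$$
to reduce to Cherlin's theorem on commutative nilrings [Ch]. He conjectures this identity, over sufficiently large fields, when principal ideals have class at most $d$, and verifies it for $d\le4$.

In §3 we prove a group version for every $d$, for products of toasties. It lets us carry out a coding in the style of Cherlin directly in the group.

In §5 we treat groups with no abelian subnormal subgroups by a different coding. It uses chains of normal closures, as in [Ma], and centres of finite subgroups, as in [Kr].

## 2. Preliminaries

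We write $x^g=g^{-1}xg$ and $[x,g]=x^{-1}x^g$. Longer commutators are left-normed, and $\gamma_r$ denotes the $r$th term of the lower central series. The normal closure of $x_1,\dots,x_r$ in $G$ is $N(x_1,\dots,x_r)$. We put $[n]=\{1,\dots,n\}$.

### Countable categoricity

Our ω-categorical groups are countable, and may be finite. By the Ryll-Nardzewski theorem, $G$ is ω-categorical exactly when $\operatorname{Aut}(G)$ has finitely many orbits on each $G^n$. The following consequences are standard.

- $G$ is locally finite.
- Every $\operatorname{Aut}(G)$-invariant relation is definable. In particular, $x\in N(y_1,\dots,y_r)$ is definable.
- If $K\trianglelefteq H\le G$ are invariant under the stabilizer of a finite tuple, then $H/K$ is ω-categorical and interpretable in $G$ with parameters.
- $G$ has a finite characteristic series with characteristically simple factors.

For $z\in G$, put $G_0(z)=G$ and let $G_{i+1}(z)$ be the normal closure of $z$ in $G_i(z)$. These subgroups are invariant under the stabilizer of $z$, so the chain becomes constant. Its last term $L(z)$ is the smallest subnormal subgroup containing $z$.

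We use three published structure theorems.

**Fact A** [Wi]. A soluble, locally nilpotent ω-categorical group is nilpotent.

**Fact B** [Wi, Ap]. An infinite, characteristically simple ω-categorical group is elementary abelian, a perfect $p$-group, or isomorphic to $B(F)$ or $B^-(F)$ for a finite nonabelian simple group $F$. Here $B(F)$ is the group of continuous functions from the Cantor set to $F$, and $B^-(F)$ is the subgroup of functions taking the value 1 at a fixed point.

**Fact C** [AM]. A soluble ω-categorical group that is not nilpotent-by-finite interprets the countable atomless Boolean algebra.

### The dividing lines

By compactness, a formula $\varphi(x;y)$ has TP₂ if, for every $n$, there are tuples $b_{ji}$ ($j,i\in[n]$) such that:

- for each $j$, the formulas $\varphi(x;b_{ji})$ are pairwise inconsistent;
- for each $f:[n]\to[n]$, the set $\{\varphi(x;b_{j,f(j)}):j\in[n]\}$ is consistent.

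A formula $\varphi(x;y_1,\dots,y_k)$ has $\mathrm{IP}_k$ if, for every $n$, there are tuples $b_{l,i}$ ($l\in[k]$, $i\in[n]$) and $a_S$ ($S\subseteq[n]^k$) such that
$$\varphi(a_S;b_{1,i_1},\dots,b_{k,i_k})\iff(i_1,\dots,i_k)\in S.$$

A theory is NTP₂ if no formula has TP₂, and $k$-dependent if no formula has $\mathrm{IP}_k$. Both properties pass to structures interpretable with parameters.

### Commutators

An *outer commutator word* is a word built from distinct variables by taking commutators, with each variable used once.

**Lemma 4.** Let $w$ be an outer commutator word, $G$ any group, and $N\trianglelefteq G$.

1. If at least $r\ge1$ arguments of $w$ lie in $N$, its value lies in $\gamma_r(N)$.
2. Substitute $u_1^{g_1},\dots,u_r^{g_r}$ for $r\ge1$ of the variables and fixed elements of $G$ for the others, where the $g_i\in G$ are fixed. The resulting map $N^r\to\gamma_r(N)/\gamma_{r+1}(N)$ is a homomorphism in each $u_i$.
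3. If $U$ is a conjugation-invariant generating set of $G$, the values of $w$ on $U$ generate the verbal subgroup $w(G)$. If $G$ is perfect, then $w(G)=G$.

*Proof.* Each part follows by induction on $w$.

Part (1) uses normality and $[\gamma_i(N),\gamma_j(N)]\le\gamma_{i+j}(N)$.

For (2), commutation induces bi-additive maps between the lower central factors of $N$. Also, for fixed $h\in G$, the maps $v\mapsto v^h$, $v\mapsto[v,h]$ and $v\mapsto[h,v]$ induce endomorphisms of each factor.

For (3), if $A$ and $B$ are conjugation-invariant subsets of $G$, then the elements $[a,b]$ with $a\in A$, $b\in B$ form a conjugation-invariant generating set of $[\langle A\rangle,\langle B\rangle]$. ∎

## 3. Characteristically simple groups with an abelian normal subgroup

**Proposition 5.** Let $G$ be a characteristically simple group such that $\operatorname{Aut}(G)$ has finitely many orbits on $G^3$. If $G$ has a nontrivial abelian normal subgroup, then $G$ is abelian.

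Throughout this section, suppose that $G$ is a counterexample. Then $G$ is perfect.

### 3.1. The top degree

Let
$$T=\{c\in G:N(c)\text{ is abelian}\},$$
and let $T_s$ be the set of products of $s$ elements of $T$.

The set $T$ is invariant under automorphisms and inversion. It contains 1 and a nontrivial element, so it generates $G$. The invariant sets $T_1\subseteq T_2\subseteq\cdots$ stabilize, and therefore $G=T_m$ for some $m$.

By Fitting's theorem, a product of $s$ abelian normal subgroups has class at most $s$. Thus every $N(x)$ has class at most $m$.

Let $d\ge1$ be the largest integer such that $\gamma_d(N(x))\ne1$ for some $x\in T_d$. Then
$$\gamma_{d+1}(N(x))=1\qquad\text{for all }x\in T_{d+1}.\tag{1}$$
Put $\varepsilon=(-1)^d$.

A *block* is a function of the form
$$\alpha(x)=[x^{g_1},\dots,x^{g_d}],$$
with $g_1,\dots,g_d\in G$ fixed. For $d=1$ this means $x^{g_1}$. By (1),
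$$\alpha(x)\in Z(N(x))\qquad\text{for all }x\in T_d.\tag{2}$$

The set $U$ of all values of blocks on $T_d$ is invariant under automorphisms. It contains a nontrivial element, by the choice of $d$ and Lemma 4(3) applied to $N(x)$. Hence $U$ generates $G$.

### 3.2. The interchange identity

**Lemma 6.** Let $x,y\in T_d$, and let $\alpha,\beta$ be blocks. Suppose that two arguments of an outer commutator word are $\alpha(x)$ and $\beta(y)$, and that the other arguments are arbitrary elements of $G$. Replacing these two arguments by $\alpha(y)$ and $\beta(x)$ raises the value to the power $\varepsilon$.

*Proof.* Write $x=c_1\cdots c_d$ and $y=c_{d+1}\cdots c_{2d}$ with $c_i\in T$. Put $N=N(c_1,\dots,c_{2d})$, so that $\gamma_{2d+1}(N)=1$.

Replace the $d$ occurrences of the variable in $\alpha$ by $u_1,\dots,u_d$, and those in $\beta$ by $u_{d+1},\dots,u_{2d}$. By Lemma 4(2), this gives a map
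$$\Phi:N^{2d}\to\gamma_{2d}(N)$$
that is a homomorphism in each variable. We write its abelian target additively.

For $\sigma\in\operatorname{Sym}([2d])$, put
$$\Phi_\sigma=\Phi(c_{\sigma(1)},\dots,c_{\sigma(2d)}).$$
By Lemma 4(1), $\Phi$ vanishes whenever some $c_i$ is used twice. Consequently
$$\Phi(x,\dots,x,y,\dots,y)=\sum_{\sigma([d])=[d]}\Phi_\sigma,\qquad
\Phi(y,\dots,y,x,\dots,x)=\sum_{\sigma([d])\cap[d]=\varnothing}\Phi_\sigma.\tag{3}$$

Fix $\sigma$ and a set $J\subseteq[2d]$ of size $d+1$. In $\Phi_\sigma$, replace each $c_j$ with $j\in J$ by the same element $\prod_{i\in J}c_i\in T_{d+1}$. The value is zero by (1) and Lemma 4(1). Expanding gives
$$\sum_{\tau\in\operatorname{Sym}(J)}\Phi_{\tau\sigma}=0.\tag{4}$$

For $A\subseteq[d]$, let $s_A$ be the sum of $\Phi_\sigma$ over all $\sigma$ with $A\subseteq\sigma([d])$. If $A\ne[d]$, choose a set $J$ of size $d+1$ disjoint from $A$. The index set of $s_A$ is a union of cosets $\operatorname{Sym}(J)\sigma$, so $s_A=0$ by (4). Inclusion–exclusion now gives
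$$\sum_{\sigma([d])\cap[d]=\varnothing}\Phi_\sigma=\sum_{A\subseteq[d]}(-1)^{|A|}s_A=(-1)^ds_{[d]}.$$
By (3), this is the assertion. ∎

### 3.3. Coding a cycle

For $a,b\in G$, let $\Gamma(a,b)$ be the directed graph on $G$ with edges
$$[g,a]\longrightarrow[g,b]\qquad(g\in G).$$
For each $n\ge3$, we find $a,b,w_0$ such that the shortest closed walk of positive length through $w_0$ in $\Gamma(a,b)$ has length $n$. This length is an invariant of the orbit of $(a,b,w_0)$, so we obtain infinitely many orbits on $G^3$.

Use indices in $\mathbb Z/n\mathbb Z=\{0,\dots,n-1\}$. Since $G$ is perfect and generated by $U$, Lemma 4(3) provides blocks $\alpha_i,\beta_i$ and elements $x_i,y_i\in T_d$ such that
$$\Bigl[\,[\alpha_1(x_1),\dots,\alpha_{n-1}(x_{n-1})],\ [\alpha_0(x_0),\beta_0(y_0)],\ \beta_1(y_1),\dots,\beta_{n-1}(y_{n-1})\Bigr]\ne1.\tag{5}$$

For $i\ne0$, let $\tau_i$ be the transposition $(0\ i)$ and put $\varepsilon_i=\varepsilon$. Let $\tau_0$ be the identity and put $\varepsilon_0=1$. Define
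$$\begin{aligned}
e_{ij}&=[\alpha_0(x_i),\beta_0(y_j)],\\
z_i&=[\alpha_1(x_{\tau_i(1)}),\dots,\alpha_{n-1}(x_{\tau_i(n-1)})]^{\varepsilon_i},\\
w_j&=[z_0,e_{0j}],\\
f_j(v)&=[v,\beta_1(y_{\tau_j(1)}),\dots,\beta_{n-1}(y_{\tau_j(n-1)})]^{\varepsilon_j}\qquad(v\in G).
\end{aligned}$$
Also put
$$P_i=\prod_{l\ne i}N(x_l),\qquad Q_j=\prod_{l\ne j}N(y_l).$$

We need four properties.

**(i) The element $z_i$ centralizes $P_i$.** For each $l\ne i$, its defining commutator has an entry in the normal subgroup $Z(N(x_l))$, by (2). So $z_i\in Z(N(x_l))$.

**(ii) The value $f_j(v)$ depends only on $v$ modulo $Q_j$.** Fix $l\ne j$. One of the block entries of $f_j(v)$ lies in $Z(N(y_l))$. Changing $v$ modulo $N(y_l)$ changes the partial commutator preceding that entry only modulo $N(y_l)$. Its commutator with that entry is therefore unchanged. Apply this to each $l\ne j$ in turn.

**(iii) We have $[z_i,e_{ij}]=w_j$.** This is the definition when $i=0$. Otherwise, interchanging $x_0$ and $x_i$ by Lemma 6 gives $[z_i^\varepsilon,e_{ij}]=w_j^\varepsilon$. By the proof of (i), $z_i$ lies in an abelian normal subgroup, so $[z_i^\varepsilon,e_{ij}]=[z_i,e_{ij}]^\varepsilon$.

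**(iv) We have $f_j([g,e_{ij}])=f_0([g,e_{i0}])$ for every $g\in G$.** For $j\ne0$, interchange $y_0$ and $y_j$ by Lemma 6.

Now set
$$a=e_{00}e_{11}\cdots e_{n-1,n-1},\qquad b=e_{01}e_{12}\cdots e_{n-1,0}.$$
Since $e_{ij}\in N(x_i)\cap N(y_j)$, we have $a\equiv e_{ii}$ and $b\equiv e_{i,i+1}$ modulo $P_i$. By (i) and (iii),
$$[z_i,a]=w_i,\qquad[z_i,b]=w_{i+1}.$$
Thus $w_0\to w_1\to\cdots\to w_{n-1}\to w_0$ is a closed walk of length $n$.

Similarly, $a\equiv e_{jj}$ modulo $Q_j$, and $b\equiv e_{j,j+1}$ modulo $Q_{j+1}$. By (ii) and (iv), every $g\in G$ satisfies
$$f_j([g,a])=f_0([g,e_{j0}])=f_{j+1}([g,b]).$$
Hence $f_j(v)=f_{j+1}(v')$ for every edge $v\to v'$ and every $j$. A closed walk of length $\ell$ through $w_0$ therefore gives
$$f_0(w_0)=f_\ell(w_0).$$

By (5), $f_0(w_0)\ne1$. If $j\ne0$, then $w_0\in N(y_0)\le Q_j$, so $f_j(w_0)=1$ by (ii). Therefore $n$ divides $\ell$. This proves Proposition 5. ∎

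## 4. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* The subgroup $\operatorname{Fit}(G)$ is characteristic, hence ω-categorical. By Fitting's theorem it is locally nilpotent, and each of its elements has nilpotent normal closure.

Take a finite characteristic series of $\operatorname{Fit}(G)$ with characteristically simple factors. In any factor, the normal closure of a nontrivial element is nilpotent, and its centre is a nontrivial abelian normal subgroup. By Proposition 5, all factors are abelian. So $\operatorname{Fit}(G)$ is soluble, and it is nilpotent by Fact A.

Now let $c$ belong to an abelian subnormal subgroup. Then $\langle c\rangle$ is subnormal, so the series $G_i=G_i(c)$ ends at $\langle c\rangle$.

Each $G_i$ is ω-categorical. By the first part, $\operatorname{Fit}(G_{i+1})$ is nilpotent. It is characteristic in $G_{i+1}\trianglelefteq G_i$, so
$$\operatorname{Fit}(G_{i+1})\le\operatorname{Fit}(G_i).$$
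It follows that $c\in\operatorname{Fit}(G)$. ∎

*Proof of Corollary 3.* Suppose that $G$ is not nilpotent. By Theorem 2, the group $\bar G=G/\operatorname{Fit}(G)$ is nontrivial.

The preimage of $\operatorname{Fit}(\bar G)$ is characteristic and soluble, hence nilpotent by Fact A. Thus $\operatorname{Fit}(\bar G)=1$. By Theorem 2, $\bar G$ has no nontrivial abelian subnormal subgroup. This excludes (a).

Starting from $1\ne c_1\in\bar G$, we can therefore choose $g_i\in\bar G$ successively so that
$$c_{i+1}=[c_i,c_i^{g_i}]\ne1.$$
For $H=\langle c_1,g_1,\dots,g_{r-1}\rangle$, we have
$$1\ne c_r\in H^{(r-1)}\le\gamma_{2^{r-1}}(H).$$
Lifting the generators to $G$ excludes (b).

Locally nilpotent 4-Engel groups are Fitting groups [Tr], so (c) follows from (a).

The class of a finite $r$-generator group is $O(r)$ in exponent 4 [GN] and in exponent 5 [Hi]. In exponent 7 it is at most $51r^8$ [VL]. So (d) follows from (b). ∎

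## 5. Groups without abelian subnormal subgroups

**Proposition 7.** Let $G\ne1$ be a locally nilpotent ω-categorical group with no nontrivial abelian subnormal subgroup. Then its theory has TP₂, and has $\mathrm{IP}_k$ for every $k\ge1$.

Fix such a group $G$. Let $\mathcal S$ be the set of its nontrivial subnormal subgroups. Every member of $\mathcal S$ has trivial centre. Normal closures $N(\cdot)$ are always taken in $G$.

### 5.1. Storing elements

**Lemma 8.** For $M\in\mathcal S$ and $n\ge1$, there are $c_1,\dots,c_n,t\in M$, with $t\ne1$, such that the $c_i$ are nontrivial and pairwise distinct modulo $N(t)$.

*Proof.* Choose $1\ne c_1\in M$. Since $Z(M)=1$, we can successively choose $g_i\in M$ with $c_{i+1}=[c_i,g_i]\ne1$.

We claim that $c_i\notin N(c_{i+1})$. Otherwise, write $c_i$ as a product of conjugates of $[c_i,g_i]^{\pm1}$. Let $H$ be generated by $c_i$, $g_i$ and the conjugating elements. Then $c_i\in\gamma_r(H)$ implies $c_i\in\gamma_{r+1}(H)$. Since $H$ is nilpotent, this forces $c_i=1$, a contradiction.

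Thus $N(c_1)>N(c_2)>\cdots$, and $t=c_{n+1}$ works. ∎

For $z\ne1$, define
$$D(z)=\langle[z,a]:a\in L(z)\rangle.$$
This subgroup is normal in $L(z)$. It is nontrivial because $Z(L(z))=1$. Hence $D(z)\in\mathcal S$.

For each $r$, consider the set of pairs $(z,c)$ such that $c$ is a product of $r$ elements $[z,a]$ with $a\in L(z)$. These sets form an increasing chain of invariant subsets of $G^2$, so they stabilize at some $r=K$. Put
$$W(z,a)=[z,a_1]\cdots[z,a_K]\qquad\text{for }a=(a_1,\dots,a_K).$$
Since $G$ is periodic, no inverses are needed to generate $D(z)$. Therefore
$$D(z)=\{W(z,a):a\in L(z)^K\}\qquad\text{for all }z\ne1.\tag{6}$$

The next lemma stores arbitrarily many elements in a tuple of fixed length $K$. Each can be recovered modulo a normal subgroup.

**Lemma 9.** Let $M\in\mathcal S$, let $n\ge1$, and let $I$ be a finite set. Suppose that for every $P\in\mathcal S$ we are given elements
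$$1\ne t(P)\in P,\qquad c_{j,\lambda}(P)\in P\quad(j\in[n],\ \lambda\in I).$$
Then there are elements $z_j\in M$, subgroups $P_j\in\mathcal S$ contained in $M$, and tuples $X_\lambda\in M^K$ with the following properties. Writing $t_j=t(P_j)$, we have $N(t_1)\ge\cdots\ge N(t_n)$ and
$$W(z_j,X_\lambda)\equiv c_{j,\lambda}(P_j)\pmod{N(t_j)}$$
for all $j$ and $\lambda$.

*Proof.* We construct nontrivial normal subgroups $M=M_1\ge M_2\ge\cdots$ of $M$, together with tuples $a_{j,\lambda}\in M_j^K$.

At stage $j$, let $E$ be generated by one nontrivial element of $M_j$ and all entries of the tuples $a_{i,\lambda}$ with $i<j$. Then $E\le M$ is nilpotent, and $E\cap M_j$ is a nontrivial normal subgroup of $E$. Choose
$$1\ne z_j\in Z(E)\cap M_j.$$

Put $P_j=D(z_j)$. Since $M_j$ is subnormal in $G$, we have $P_j\le L(z_j)\le M_j$. By (6), we can choose $a_{j,\lambda}\in M_j^K$ with
$$W(z_j,a_{j,\lambda})=c_{j,\lambda}(P_j).$$
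Set $M_{j+1}=M_j\cap N(t_j)$. This is normal in $M$ and contains $t_j\ne1$. At the next stage we obtain $t_{j+1}\in M_{j+1}\le N(t_j)$.

Finally, multiplying coordinatewise, put
$$X_\lambda=a_{1,\lambda}a_{2,\lambda}\cdots a_{n,\lambda}.$$
In each coordinate, the factors before the $j$th commute with $z_j$, and those after it lie in $N(t_j)$. Hence $W(z_j,X_\lambda)\equiv W(z_j,a_{j,\lambda})$ modulo $N(t_j)$. ∎

### 5.2. The tree property

Let $\varphi(x;z,c,t)$ be a formula, with $x$ of length $K$, expressing
$$W(z,x)\equiv c\pmod{N(t)}.$$

Fix $n$. For every $P\in\mathcal S$, choose $c_1(P),\dots,c_n(P),t(P)$ by Lemma 8. Apply Lemma 9 with $M=G$, with $I$ the set of functions $f:[n]\to[n]$, and with $c_{j,f}(P)=c_{f(j)}(P)$.

Consider the array
$$\varphi(x;z_j,c_i(P_j),t_j)\qquad(j,i\in[n]).$$
For fixed $j$, these formulas are pairwise inconsistent, since the $c_i(P_j)$ are distinct modulo $N(t_j)$. The path given by $f$ is realized by $X_f$. Thus $\varphi$ has TP₂.

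### 5.3. Higher independence

We prove the following statement by induction on $k\ge0$.

> $(*_k)$ There are finite tuples of variables $x,y_1,\dots,y_k$ and group words $u(x,y),v_1(y),\dots,v_k(y)$, where $y=(y_1,\dots,y_k)$, with the following property. For every $n\ge1$ and $M\in\mathcal S$, there are tuples $a_S$ ($S\subseteq[n]^k$) and $b_{l,i}$ ($l\in[k]$, $i\in[n]$) from $M$, and an element $1\ne t\in M$, such that
> $$u(a_S,b_\iota)\notin N(v_1(b_\iota),\dots,v_k(b_\iota),t)\iff\iota\in S.$$
> Here $\iota\in[n]^k$ and $b_\iota=(b_{1,\iota_1},\dots,b_{k,\iota_k})$.

For $k=0$, the set $[n]^0$ has one element. Take $u(x)=x$. Choose $c_1,t$ by Lemma 8, and put $a_\varnothing=1$ and $a_{[n]^0}=c_1$.

Assume $(*_k)$. If $X$ is a tuple of length $Kr$, let $W(z,X)$ be the $r$-tuple obtained by applying $W(z,\cdot)$ to its consecutive segments of length $K$.

Take tuples of variables $X,Y_1,\dots,Y_k$, each $K$ times as long as the corresponding old tuple, and put $Y_{k+1}=(z,s)$. Define
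$$\begin{aligned}
u'&=u\bigl(W(z,X),W(z,Y_1),\dots,W(z,Y_k)\bigr),\\
v'_l&=v_l\bigl(W(z,Y_1),\dots,W(z,Y_k)\bigr)\qquad(l\in[k]),\\
v'_{k+1}&=s.
\end{aligned}$$

Fix $n$ and $M$. For each $P\in\mathcal S$, choose witnesses $a_S(P),b_{l,i}(P),t(P)$ for $(*_k)$ in $P$. For $R\subseteq[n]^{k+1}$, write
$$R_j=\{\iota\in[n]^k:(\iota,j)\in R\}.$$

Apply Lemma 9 simultaneously to all coordinates of these tuples. It gives $z_j,P_j,t_j$ and tuples $A_R,B_{l,i}$ from $M$ such that
$$W(z_j,A_R)\equiv a_{R_j}(P_j),\qquad W(z_j,B_{l,i})\equiv b_{l,i}(P_j)\pmod{N(t_j)}.\tag{7}$$
Put $B_{k+1,j}=(z_j,t_j)$ and $t=t_n$.

Evaluate the new words at $A_R$ and the parameters indexed by $(\iota,j)$. Then $v'_{k+1}=t_j$ and $t\in N(t_j)$. By (7),
$$N(v'_1,\dots,v'_{k+1},t)=N\bigl(v_1(b_\iota(P_j)),\dots,v_k(b_\iota(P_j)),t_j\bigr).$$
Also by (7), $u'$ is congruent to $u(a_{R_j}(P_j),b_\iota(P_j))$ modulo this subgroup. By $(*_k)$, it lies outside the subgroup exactly when $\iota\in R_j$. This proves $(*_{k+1})$.

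For $k\ge1$, the relation displayed in $(*_k)$ is defined by a formula independent of $n$. After appending $t$ to the tuple $x$, that formula has $\mathrm{IP}_k$. This completes the proof of Proposition 7. ∎

## 6. Proof of Theorem 1

We first record two standard observations.

**The atomless Boolean algebra has TP₂ and $\mathrm{IP}_k$ for all $k$.** For TP₂, take disjoint nonzero elements $b_j$ and, for each $j$, distinct elements $c_{ji}\le b_j$. Use the formulas $x\wedge b_j=c_{ji}$.

For $\mathrm{IP}_k$, take disjoint nonzero elements $e_\iota$ ($\iota\in[n]^k$) and put
$$b_{l,i}=\bigvee_{\iota_l=i}e_\iota,\qquad a_S=\bigvee_{\iota\in S}e_\iota.$$
Use the formula $x\wedge y_1\wedge\cdots\wedge y_k\ne0$.

**The groups $B(F)$ and $B^-(F)$ interpret the atomless Boolean algebra.** Since $F$ is nonabelian simple, two functions $f,g$ have disjoint supports exactly when $[f,g^h]=1$ for all $h$. Every clopen subset of a support is itself a support, so inclusion of supports is also definable. The supports contained in one fixed nonempty support form an atomless Boolean algebra.

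Now let $G$ be ω-categorical and either NTP₂ or $k$-dependent. Take a finite characteristic series with characteristically simple factors. Each factor inherits the hypothesis. By the two observations, no factor is $B(F)$ or $B^-(F)$.

Suppose that a nontrivial factor $H$ is a perfect $p$-group. It is locally finite, hence locally nilpotent. By Theorem 2, $\operatorname{Fit}(H)$ is nilpotent. It is therefore a proper characteristic subgroup, and so is trivial. By Theorem 2 again, $H$ has no nontrivial abelian subnormal subgroup. This contradicts Proposition 7.

By Fact B, every factor is finite or abelian. Let $C$ be the intersection of the centralizers in $G$ of the finite factors. Then $C$ is characteristic of finite index. Intersecting the series with $C$ gives a series with abelian factors, so $C$ is soluble.

The group $C$ cannot interpret the atomless Boolean algebra. By Fact C it is nilpotent-by-finite, and therefore so is $G$. ∎
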